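\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{\Large\bf Stochastic flows and convergence uniformly in the initial value for stochastic parabolic equations with nonlinear multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper asks when a stochastic parabolic equation with nonlinear It\^o noise can be solved for all initial values outside a single null set. We prove that every semilinear equation with Lipschitz coefficients has a continuous stochastic flow, provided that the eigenvalues of its self-adjoint linear part satisfy $\sum_k(k\lambda_k)^{-1/2}<\infty$. If $\lambda_k=O(k\log^2k)$, we construct a Lipschitz equation without a continuous flow, using one Brownian motion and smooth initial values. Thus, for the Laplacian, Lipschitz continuity guarantees a flow exactly in dimension one. For the three-dimensional stochastic Allen--Cahn equation, we obtain a flow when the pointwise diffusion coefficients have a H\"older continuous derivative. In that case the finite element Euler scheme converges in probability, uniformly in time, in space and over compact sets of initial values.
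\end{abstract}

\section{Introduction}
Let $E$ be a separable real Hilbert space with norm $|\cdot|$. Let $A$ be a self-adjoint operator on $E$ with an orthonormal eigenbasis $(e_k)_{k\ge1}$ and eigenvalues $0<\lambda_1\le\lambda_2\le\cdots\to\infty$. We consider the equation
\begin{equation}\label{eq:abs}
\mathrm du=\big(-Au+b(u)\big)\dd t+G(u)\dd W_H,\qquad u(s)=v,
\end{equation}
with Lipschitz coefficients $b$ and $G$, and the stochastic Allen--Cahn equation
\begin{equation}\label{eq:AC}
\mathrm dy=(\Delta y+y-y^3)\dd t+F(y)\dd W_H,\qquad y(s)=v,
\end{equation}
on a three-dimensional domain. It\^o calculus defines their solutions up to a null set that depends on $(s,v)$. A numerical scheme, in contrast, turns one sample of the noise into a continuous function of $v$. These functions can converge locally uniformly only if the exact solution also has a version that is continuous in $v$. The same property is the starting point of the theory of random dynamical systems \cite{Arnold}.

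For a fixed initial value, the approximation of \eqref{eq:AC} is well understood. Majee and Prohl \cite{MP} and Liu and Qiao \cite{LQ} proved strong convergence rates. Li and Zhou \cite{LZ} moved the maximum over time inside the expectation, and obtained the rate $h^{2-\varepsilon}+\tau^{1/2}$ in $L^q$-norms. Evangelopoulos-Ntemiris \cite{EN} treated variable coefficients, and Bai, Cui and Li \cite{BCL} proved discrete stochastic maximal regularity on convex polyhedra. These estimates do not control a supremum over initial values.

In finite dimensions, Lipschitz equations have continuous flows by Kolmogorov's theorem \cite{Kunita}. That theorem is unavailable for an infinite-dimensional parameter. Indeed, flows may fail to exist for linear equations with infinitely many Brownian motions \cite{Skorohod} and for delay equations \cite{Mohammed}. For parabolic equations with linear noise, flows were constructed by Flandoli \cite{Flandoli} and by Mohammed, Zhang and Zhao \cite{MZZ}. Rough paths and regularity structures allow nonlinear noise, but require coefficients with more than two derivatives; see Gubinelli and Tindel \cite{GT}, Hairer and Pardoux \cite{HP}, Gerasimovi\v cs and Hairer \cite{GH}, and Hesse and Neam\c tu \cite{HN}.

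To our knowledge, the existence of a flow under the usual Lipschitz hypothesis has remained open, even for the one-dimensional heat equation. The difficulty has led to substitutes for the pathwise theory, such as mean random dynamical systems \cite{Wang}.

Our contributions are the following.
\begin{itemize}
\item If
\begin{equation}\label{eq:dini}
\sum_{k=1}^\infty(k\lambda_k)^{-1/2}<\infty,
\end{equation}
then \eqref{eq:abs} has a continuous flow for \emph{all} Lipschitz $b$ and $G$. No differentiability, commutativity or nondegeneracy is needed, and the noise may be infinite-dimensional.
\item If $\lambda_k=O(k\log^2k)$, then this conclusion fails, even for one Brownian motion and smooth initial values. In particular, when $\lambda_k\asymp k\log^\nu(k+1)$, all Lipschitz equations have continuous flows if and only if $\nu>2$.
\item In three dimensions, we use the pointwise structure of $F$. If the coefficients considered in \cite{LZ} have an $\alpha$-H\"older derivative for some $\alpha>0$, then \eqref{eq:AC} has a locally Lipschitz flow $\varphi$. Moreover, the scheme of \cite{LZ} satisfies
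\[
\sup_{v\in\mathcal K}\max_{0\le j\le J}\norm{Y_j^v-\varphi_{0,t_j}(v)}_{L^\infty}\longrightarrow0\quad\text{in probability}
\]
for every compact set $\mathcal K$ of continuous initial values.
\end{itemize}

The threshold has the following explanation. After time $\delta$, about $k\,\#\{i:\lambda_i\le k/\delta\}$ bits describe a solution to accuracy $e^{-k}$. Over the same time, the noise magnifies a given perturbation by $e^k$ with probability about $e^{-ck^2/\delta}$. If the eigenvalues grow fast enough, there are too few distinguishable solutions for this to happen to any of them. Otherwise, an initial value can store enough of the future of the noise to exploit it.

The proofs combine Dudley's chaining \cite{Dudley} with the determining modes and squeezing arguments of Foias and Prodi \cite{FP} and Ladyzhenskaya \cite{Lady}. The deterministic squeezing argument presupposes a flow, so we prove the covering bounds and the stability bounds together, by induction. We also borrow logarithmic quantization from control theory \cite{EM}, the discrete rough path estimate of Davie \cite{Davie} in a semigroup form as in \cite{GT}, and Davies' exponential weights \cite{Davies}.

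Section \ref{sec:setup} fixes the assumptions. Section \ref{sec:main} describes the discretization and states the three theorems, which are proved in Section \ref{sec:proofs}. Section \ref{sec:concl} records what remains open.

\section{Mathematical Setup}\label{sec:setup}
We work on a filtered probability space $(\Omega,\mathcal F,(\mathcal F_t),\PP)$ satisfying the usual conditions. The process $W_H$ is a cylindrical Brownian motion on a separable Hilbert space $H$, with coordinates $\beta_n$ in an orthonormal basis $(h_n)$. We write $\gamma(H,E)$ for the Hilbert--Schmidt operators. In \eqref{eq:abs}, the maps $b:E\to E$ and $G:E\to\gamma(H,E)$ have Lipschitz constant $L$, and $u^{s,v}$ denotes the mild solution.

For \eqref{eq:AC}, let $\mathcal O\subset\mathbb R^3$ be a bounded convex domain with smooth boundary, and let $\Delta$ be the Dirichlet Laplacian. The state space is the space $C_0$ of continuous functions vanishing on $\partial\mathcal O$, with the maximum norm $\norm\cdot_\infty$. Its elements are extended by zero. We set
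\[
F(y)h_n:=\sqrt{\mu_n}\,f_n(\cdot,y(\cdot)),\qquad \mu_n\ge0,\quad\sum_n\mu_n<\infty .
\]
As in \cite{LZ}, we assume that $f_n(\cdot,0)=0$ on $\partial\mathcal O$ and that, uniformly in $n$,
\begin{equation}\label{eq:f}
|f_n(x,y)|\le C_F(1+|y|),\qquad |f_n(x,y)-f_n(x',y')|\le C_F\big((1+|y|)|x-x'|+|y-y'|\big).
\end{equation}
Our additional assumption is that $f_n$ is differentiable in $y$ and, for some $\alpha\in(0,1]$,
\begin{equation}\label{eq:holder}
|\partial_yf_n(x,y)-\partial_yf_n(x,y')|\le C_F|y-y'|^\alpha .
\end{equation}

We recall some standard facts. For bounded $\mathcal F_s$-measurable $v\in C_0$, equation \eqref{eq:AC} has a unique mild solution $y^{s,v}$ with continuous paths in $C_0$, and
\begin{equation}\label{eq:moment}
\EE\sup_{s\le t\le T}\norm{y^{s,v}(t)}_\infty^p\le c\big(1+\EE\norm v_\infty^p\big)
\end{equation}
for all large $p$; see \cite{KvN}. Ordered initial values give ordered solutions, by It\^o's formula for the squared $L^2$-norm of the positive part of their difference.

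When discussing both equations, we write $u^{s,v}$ for the solution and $(\mathsf E,\norm\cdot)$ for the state space. Solutions depend Lipschitz continuously on their initial values in mean square, in $E$ and in $L^2(\mathcal O)$ respectively. Furthermore, for fixed $v\in\mathsf E$ and $\varepsilon>0$,
\begin{equation}\label{eq:short}
\PP\Big(\sup_{0\le r\le\delta}\norm{u^{s,v}(s+r)-v}>\varepsilon\Big)=o(\delta)\quad\text{as }\delta\to0,
\end{equation}
and the left side does not depend on $s$. Indeed, the semigroup is strongly continuous, and the factorization method bounds the suprema of the two convolutions by $O(\delta^{1/4})$ in every $L^p(\Omega)$.

A \emph{continuous flow} is a random continuous map $(s,t,v)\mapsto\varphi_{s,t}(v)\in\mathsf E$, defined for $0\le s\le t$ and $v\in\mathsf E$, with two properties. First, almost surely,
\[
\varphi_{s,s}=\Id,\qquad\varphi_{r,t}\circ\varphi_{s,r}=\varphi_{s,t}\qquad\text{for all }s\le r\le t .
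\]
Second, $\varphi_{s,\cdot}(v)=u^{s,v}$ almost surely for each $(s,v)$.

\section{Full Discretization and Main Results}\label{sec:main}
Consider conforming quasi-uniform tetrahedral meshes of size $h$ on polyhedra approximating $\mathcal O$, with boundary vertices on $\partial\mathcal O$. Let $X_h\subset C_0$ be the piecewise linear finite element space, $P_h$ the $L^2$-projection onto it, and $\Delta_h$ the discrete Laplacian. With $\tau=T/J$ and $t_j=j\tau$, the scheme of \cite{LZ} is
\begin{equation}\label{eq:Y}
Y_{j+1}-Y_j=\tau\big(\Delta_hY_{j+1}+Y_j-P_hY_{j+1}^3\big)+P_h\int_{t_j}^{t_{j+1}}F(Y_j)\dd W_H,\qquad Y_0=P_hv .
\end{equation}
The noise term is a Gaussian field on the finite-dimensional space $X_h$, evaluated at $Y_j$. We take its continuous version, so that the solution $Y^v_j$ is continuous in $v$.

Li and Zhou \cite[Proposition 2.1 and Theorem 3.1]{LZ} proved, in particular, the following. Let $v\in C_c^\infty(\mathcal O)$, $\tau\le h^2$, $p,q\in(2,\infty)$ and $\varepsilon>0$. Then $y^{0,v}\in L^p(\Omega;C([0,T];W^{1,\infty}))$, and $\max_j\norm{Y_j^v-y^{0,v}(t_j)}_{L^q}$ is $O(h^{2-\varepsilon}+\tau^{1/2})$ in $L^p(\Omega)$. Nodal interpolation and the inverse estimate with $q=6$ then give, for each such $v$,
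\begin{equation}\label{eq:fixed}
\max_{0\le j\le J}\norm{Y_j^v-y^{0,v}(t_j)}_\infty\to0\quad\text{in probability as }h\to0,\ \tau\le h^2 .
\end{equation}

Our results are as follows.

\begin{theorem}\label{thm:flow}
Assume \eqref{eq:dini}. Then \eqref{eq:abs} has a continuous flow for all Lipschitz $b$ and $G$. Almost surely, for all $\theta\in(0,1)$ and $T>0$, the maps $\varphi_{s,t}$ are $\theta$-H\"older continuous on bounded sets, uniformly in $0\le s\le t\le T$. For $s<t$ they map bounded sets to relatively compact sets.
\end{theorem}

\begin{theorem}\label{thm:no}
Assume that $\lambda_k\le ck\log^2(k+1)$ for all $k$. There are a bounded Lipschitz function $g:E\to\mathbb R$ and a countable set $\mathcal K$, bounded in $D(A^m)$ for every $m$, with the following property. For the equation
\[
\mathrm du=-Au\dd t+g(u)e_1\dd\beta,
\]
driven by one real Brownian motion, almost surely there is no $t>0$ for which $v\mapsto u^{0,v}(t)$ is uniformly continuous on $\mathcal K$. In particular, the equation has no continuous flow.
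\end{theorem}

\begin{theorem}\label{thm:AC}
Under the assumptions of Section \ref{sec:setup}, equation \eqref{eq:AC} has a continuous flow on $C_0$. Almost surely, the maps $\varphi_{s,t}$ are Lipschitz continuous on bounded sets, uniformly in $0\le s\le t\le T$. For every compact $\mathcal K\subset C_0$,
\begin{equation}\label{eq:conv}
\sup_{v\in\mathcal K}\max_{0\le j\le J}\norm{Y_j^v-\varphi_{0,t_j}(v)}_\infty\to0\quad\text{in probability as }h\to0,\ \tau\le h^2 .
\end{equation}
\end{theorem}

\begin{remark}
We note three consequences.
\begin{enumerate}
\item For the Laplacian on a bounded domain in $\mathbb R^d$, $\lambda_k\asymp k^{2/d}$. Theorem \ref{thm:flow} applies for $d=1$, and Theorem \ref{thm:no} for $d\ge2$. For $A=\Delta^2$ the ranges are $d\le3$ and $d\ge4$.
\item For the equation of Theorem \ref{thm:no}, no approximations that are continuous in $v$ can converge in probability uniformly on $\mathcal K$, since $\mathcal K$ is relatively compact.
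\item The flows above define random dynamical systems, by the perfection argument of \cite{AS}. On the two-sided Wiener space with shifts $\vartheta_r$, construct $\varphi$ for all real $s\le t$. Let $\Omega_0$ consist of those $\omega$ for which $r\mapsto\varphi_{\cdot-r,\cdot-r}(\vartheta_r\omega)$ is almost everywhere constant. This set is shift invariant, and it has full measure by uniqueness and Fubini's theorem. Replace $\varphi(\omega)$ by that constant on $\Omega_0$, and by the identity elsewhere. Then $\varphi_{s,t}(\vartheta_r\omega)=\varphi_{s+r,t+r}(\omega)$ holds identically.
\end{enumerate}
\end{remark}

\section{Proofs}\label{sec:proofs}
We use two conventions.
\begin{itemize}
\item The constant $c$ may change from line to line, whereas numbered constants are fixed. None depends on $h$, on $\tau$, or on the finite families of solutions considered below.
\item Choices from a finite set follow a fixed ordering, so they are measurable.
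\end{itemize}
Subsection \ref{ss:pre} contains three lemmas. Subsections \ref{ss:flow} and \ref{ss:no} prove Theorems \ref{thm:flow} and \ref{thm:no}. Subsection \ref{ss:stab} gives a stability estimate for \eqref{eq:Y}, from which Subsection \ref{ss:AC} deduces Theorem \ref{thm:AC}.

\subsection{Preliminary lemmas}\label{ss:pre}
Fix a countable dense set $\mathsf E_0\subset\mathsf E$ containing $0$. For \eqref{eq:AC} we take $\mathsf E_0\subset C_c^\infty(\mathcal O)$. For $T\in\mathbb N$, let $\mathcal U_{R,T}$ be the countable family of solutions $u^{s,v}$ with $s\in[0,T]$ dyadic, $v\in\mathsf E_0$ and $\norm v\le R$.

\begin{lemma}\label{lem:ext}
Let $\theta\in(0,1]$. Suppose that almost surely, for all $R,T\in\mathbb N$, there is $K<\infty$ such that
\begin{equation}\label{eq:equi}
\norm{u(t)-u'(t)}\le K\norm{u(r)-u'(r)}^\theta
\end{equation}
whenever $r\le t\le T$ and $u,u'\in\mathcal U_{R,T}$ start no later than $r$. Then there is a continuous flow, which is $\theta$-H\"older continuous on bounded sets, uniformly in $0\le s\le t\le T$.
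\end{lemma}
\begin{proof}
By \eqref{eq:short}, the variables
\[
m_n(v):=\max_{s\in2^{-n}\mathbb Z\cap[0,T]}\ \sup_{s\le r\le s+2^{2-n}}\norm{u^{s,v}(r)-v}
\]
tend to zero in probability. Along a subsequence they do so almost surely, for all $v\in\mathsf E_0$ and $T\in\mathbb N$.

Let $(s_i,t_i,v_i)\to(s,t,v)$, where $s_i\le t_i$, $s_i$ is dyadic and $v_i\in\mathsf E_0$. Choose $\bar v\in\mathsf E_0$ close to $v$, and then $n$ with $m_n(\bar v)$ small. Choose $\bar s\in2^{-n}\mathbb Z$, $\bar s\ge0$, such that $s_i\in[\bar s,\bar s+2^{2-n}]$ for large $i$. By \eqref{eq:equi} with $r=s_i$,
\[
\norm{u^{s_i,v_i}(t_i)-u^{\bar s,\bar v}(t_i)}\le K\big(\norm{v_i-\bar v}+m_n(\bar v)\big)^\theta .
\]
Since $u^{\bar s,\bar v}$ is continuous, $u^{s_i,v_i}(t_i)$ is a Cauchy sequence. This holds for every approximating sequence, so the limits define a continuous map $\varphi$.

The H\"older bound follows from \eqref{eq:equi}. For dyadic $s\le r$ and $v\in\mathsf E_0$, apply \eqref{eq:equi} to $u^{s,v}$ and $u^{r,v'}$, and let $v'\to u^{s,v}(r)$. This gives the composition rule, which extends by continuity. Finally, approximating $(s,v)$ with $s_i\downarrow s$ and using mean square stability identifies $\varphi_{s,\cdot}(v)$ with $u^{s,v}$.
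\end{proof}

Let $w=u-u'$ be the difference of two solutions of \eqref{eq:abs} on $I=[t,t+\delta]$, with $\mathcal F_t$-measurable initial values. Define $\xi_I(u,u')\ge0$ by
\[
\sup_{0\le r\le\delta}|w(t+r)-e^{-rA}w(t)|=\big(e^{\xi_I(u,u')}-1\big)|w(t)| .
\]
If $w(t)=0$, then $w$ vanishes on $I$, and we put $\xi_I=0$.

\begin{lemma}\label{lem:two}
There is $c_0>0$, depending only on $L$, such that
\[
\PP\big(\xi_I(u,u')>x\mid\mathcal F_t\big)\le4e^{-c_0x^2/\delta}\qquad\text{for all }x>0,\ 0<\delta\le1 .
\]
\end{lemma}
\begin{proof}
Condition on $\mathcal F_t$, and divide $w$ by $|w(t)|$. It\^o's formula gives
\[
\mathrm d|w|^2\le2a|w|^2\dd r+2|w|^2\dd M,\qquad a:=L+L^2/2,
\]
where $M$ is a martingale starting from zero with $\mathrm d\langle M\rangle\le L^2\dd r$. Hence $|w|\le e^{a+M}$, and
\begin{equation}\label{eq:lognormal}
\PP\Big(\sup_I|w|>e^{a+z}\Big)\le e^{-z^2/(2L^2\delta)},\qquad z>0.
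\end{equation}
For $x$ above a constant $x_0$, the event $\xi_I>x$ implies $\sup_I|w|>e^x-2\ge e^{a+x/2}$. This proves the claim for such $x$.

For $x\le x_0$, stop when $|w|$ exceeds $e^{a+1}$, and use \eqref{eq:lognormal} with $z=1$. Before that time the differences of the coefficients are bounded by $L':=Le^{a+1}$. The drift contributes at most $L'\delta$ to the mild formula. By the exponential maximal inequality for contraction semigroups \cite{vNV}, the stopped stochastic convolution exceeds $x/2$ with probability at most $3e^{-cx^2/\delta}$. Since $e^x-1\ge x$, this settles the case $x>2L'\delta$. For $x\le2L'\delta$ the claim is trivial if $c_0$ is small.
\end{proof}

The last lemma is needed only for Theorem \ref{thm:AC}. Put $S:=(\Id-\tau\Delta_h)^{-1}P_h$ and $S^0:=P_h$, and let $p_j$ be the integral kernel of $S^j$. Define
\[
\rho_j:=\sqrt{j\tau}+h,\qquad q_j^a(x):=\rho_j^{-3}e^{-a|x|/\rho_j}.
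\]

\begin{lemma}\label{lem:kernel}
There is $\kappa>0$ such that, for $\tau\le h^2$ and $j\ge0$,
\begin{align*}
|p_j(x,z)|&\le cq_j^{16\kappa}(x-z),\\
|p_j(x,z)-p_j(x',z)|&\le c\big(|x-x'|/\rho_j\big)^{1/4}\big(q_j^{16\kappa}(x-z)+q_j^{16\kappa}(x'-z)\big).
\end{align*}
\end{lemma}
\begin{proof}
Elliptic $H^2$-regularity, the $H^1$-error estimate and the inverse estimate give the familiar bound $\norm{\nabla u_h}_{L^6}\le c\norm{\Delta_hu_h}_{L^2}$. The spectral theorem gives $\norm{\Delta_hS^{j/2}}_{\mathcal L(L^2)}\le c\rho_j^{-2}$. By Morrey's inequality, $[S^{j/2}u]_{C^{1/2}}\le c\rho_j^{-2}\norm u_{L^2}$. Averaging over balls of radius $\rho_j$ yields $\norm{S^{j/2}u}_\infty\le c\rho_j^{-3/2}\norm u_{L^2}$. By duality and composition,
\begin{equation}\label{eq:kh}
|p_j(x,z)-p_j(x',z)|\le c\rho_j^{-3}\big(|x-x'|/\rho_j\big)^{1/2}.
\end{equation}
By symmetry, the same holds in $z$.

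Let $\phi_a$ be the nodal basis, with nodes $x_a$. Write the mass and stiffness matrices as $h^3\mathsf M$ and $h\mathsf K$. Then $\mathsf M$, $\mathsf M^{-1}$ and $\mathsf K$ are uniformly bounded, and $p_j(x,z)=h^{-3}\sum_{a,b}\phi_a(x)\mathsf G_{ab}\phi_b(z)$, where
\[
\mathsf G=\mathsf M^{-1/2}(\Id+\tau h^{-2}\mathsf B)^{-j}\mathsf M^{-1/2},\qquad\mathsf B=\mathsf M^{-1/2}\mathsf K\mathsf M^{-1/2}.
\]
Fix a unit vector $\mathbf n$, and let the argument $\zeta$ denote conjugation by $\operatorname{diag}(e^{\zeta\mathbf n\cdot x_a})$. The matrices $\mathsf M$ and $\mathsf K$ couple only neighbouring nodes, so they change by $O(h|\zeta|)$ when $h|\zeta|\le1$. By the Dunford integral, $\mathsf M^{-1/2}(\zeta)$ and $\mathsf B(\zeta)$ are bounded and holomorphic on a disc of radius comparable to $1/h$.

For real $\zeta$ in half this disc, the symmetric part of $\mathsf B(\zeta)$ is
\[
\tfrac12\big(\mathsf B(\zeta)+\mathsf B(-\zeta)\big)=\mathsf B+O(h^2\zeta^2)\ge-ch^2\zeta^2 .
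\]
Consequently $\norm{\mathsf G(\zeta)}\le c(1-c\tau\zeta^2)^{-j}\le c$ for $\zeta=\kappa'/\rho_j$, with $\kappa'>0$ small. Take $\mathbf n$ in the direction of $x-z$, and average $p_j$ over balls of radius $r\le\rho_j$ about $x$ and $z$. Together with \eqref{eq:kh}, this gives
\[
|p_j(x,z)|\le c\rho_j^{-7/2}r^{1/2}+cr^{-3}e^{-\kappa'|x-z|/\rho_j}.
\]
The choice $r=\rho_j\exp(-2\kappa'|x-z|/(7\rho_j))$ proves the first estimate. Its geometric mean with \eqref{eq:kh} proves the second, after decreasing $\kappa$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flow}}\label{ss:flow}
For $\lambda,k\ge1$ and $\delta\le1$, define
\[
N(\lambda):=\sqrt\lambda+\sum_i\min\{1,\lambda^2/\lambda_i^2\},\qquad\sigma(\lambda):=\sqrt{N(\lambda)/\lambda},\qquad\Psi(\delta,k):=kN(k/\delta).
\]
For $a\ge1$ we have $N(\lambda)\le N(a\lambda)\le a^2N(\lambda)$. Moreover,
\begin{equation}\label{eq:Psi}
k\delta^{-1/2}\le\Psi(\delta,k)=\frac{k^2}{\delta}\sigma(k/\delta)^2 .
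\end{equation}
Grouping the indices $i$ dyadically, we obtain
\[
\sum_{n\ge0}\sigma(2^n)\le c+\sum_{m,n\ge0}2^{(m-n)/2}\min\{1,2^n/\lambda_{2^m}\}\le c+c\sum_{m\ge0}(2^m/\lambda_{2^m})^{1/2}<\infty,
\]
by \eqref{eq:dini} and Cauchy's condensation test. Let $\epsilon(\Lambda)$ be the supremum of $\sum_i\sigma(\Lambda_i)$ over all sequences with $\Lambda_1\ge\Lambda$ and $\Lambda_{i+1}\ge2\Lambda_i$. It follows that $\epsilon(\Lambda)\to0$ as $\Lambda\to\infty$.

The next lemma approximates any one solution by a finite list. Its point is that the exponent $k^2/\delta$ of the failure probability is much larger than the logarithm of the size of the list.

\begin{lemma}\label{lem:list}
Let $I=[t,t+\delta]$, with $\delta$ below a constant depending only on $L$. For each $D>0$ and each integer $k\ge1$, there is a list $\mathcal D(I,k)$ of at most $e^{c_1\Psi(\delta,k)}$ random elements of $E$ such that every solution $u$ on $I$ satisfies
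\[
\PP\Big(\dist\big(u(t+\delta),\mathcal D(I,k)\big)>\tfrac14De^{-k}\ \Big|\ \mathcal F_t\Big)\le e^{-ck^2/\delta}\quad\text{on }\{|u(t)|\le D\}.
\]
Here $c_1$ is absolute, and $c>0$ depends only on $L$.
\end{lemma}
\begin{proof}
Divide $I$ into $m:=k+3$ intervals of length $\delta':=\delta/m$. Let $P$ project onto the eigenvectors with $\lambda_i\le4/\delta'$. Its rank $n$ is at most $256N(k/\delta)$. For each integer $l\in[-2m,m+2]$, take a $De^l/60$-net of the ball of radius $De^l$ in $PE$. Let $Z$ be the union of these nets and $\{0\}$. We can arrange that $\#Z\le1+(3m+3)121^n$, and we have
\[
\dist(z,Z)\le|z|/20+De^{-2m}\qquad\text{for }z\in PE,\ |z|\le3De^m .
\]
For each word $(z_1,\dots,z_m)\in Z^m$, start a process $U$ from $0$ at time $t$. Let it solve \eqref{eq:abs} on each subinterval, and add $z_i$ at the end of the $i$th one. The final values form $\mathcal D(I,k)$. Since $N(k/\delta)\ge\sqrt k$, the list has the stated size.

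Given $u$, choose $z_i$ successively as a point of $Z$ nearest to $P(u-U)$ just before the $i$th jump. The resulting process is adapted. There are finitely many words, so by pathwise uniqueness its final value belongs to $\mathcal D(I,k)$ almost surely.

Let $r_i$ be $|u-U|$ just after the $i$th jump, with $r_0\le D$. Let $\xi_i$ be the variable of Lemma \ref{lem:two} for $u$ and $U$ on the $i$th subinterval. Since $0\in Z$, we always have $r_i\le e^{\xi_i}r_{i-1}$. If $\xi_i\le1/20$ and $r_{i-1}\le2De^m$, then estimating the high and low modes separately gives
\[
r_i\le\big(e^{-4}+e^{1/20}-1+e^{1/20}/20\big)r_{i-1}+De^{-2m}\le e^{-2}r_{i-1}+De^{-2m}.
\]
Put $\zeta_i:=(\xi_i+2)\mathbf 1_{\{\xi_i>1/20\}}$. Then $r_i\le e^{\zeta_i-2}r_{i-1}+De^{-2m}$ whenever $r_{i-1}\le2De^m$. On the event $\sum_i\zeta_i\le m$, induction yields
\[
r_i\le De^{m-2i}+2De^{-m},\qquad\text{and hence}\qquad r_m\le3De^{-m}\le\tfrac14De^{-k}.
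\]

If $\zeta_i>x>0$, then $\xi_i>\max\{1/20,x/41\}$, so $\xi_i^2>x/820$. Put $c':=c_0/1640$. By Lemma \ref{lem:two}, the conditional expectation of $e^{c'\zeta_i/\delta'}$ at the beginning of the $i$th subinterval is at most $5$. Therefore
\[
\PP\Big(\sum_i\zeta_i>m\ \Big|\ \mathcal F_t\Big)\le5^me^{-c'm^2/\delta}\le e^{-c'k^2/(2\delta)}
\]
for small $\delta$.
\end{proof}

Fix $T\in\mathbb N$, $\eta>0$, $D>0$ and a finite family $\mathcal U$ of solutions $u^{s,v}$. We consider dyadic intervals $I=[t,t+\delta]\subset[0,T]$ with $\delta\le\delta_0$. The number $\delta_0$, a power of two, will be chosen independently of $D$ and $\mathcal U$.

Call $u\in\mathcal U$ \emph{admissible for $I$} if it starts no later than $t-\delta$ and satisfies $|u|\le D$ up to time $t$. For integers $k\ge1$, let $\mathcal N(I,k)$ be a smallest set of admissible solutions that approximates every admissible solution within $De^{-k}$ at time $t$. These sets are $\mathcal F_t$-measurable. With $c_2:=4c_1$, define
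\[
\mathcal H_I:=\big\{\#\mathcal N(I,k)\le e^{c_2\Psi(\delta,k)}\text{ for all }k\ge1\big\}\in\mathcal F_t .
\]
The proof now proceeds in four steps.

\medskip\noindent\textbf{Step 1.} We select an event of large probability. Let $c_0c_3^2=16c_2+1$ and $g_k:=c_3k\sigma(k/\delta)$. Consider the conditions
\begin{align}
\xi_I(u,u')&\le g_k&&\text{for all }u,u'\in\mathcal N(I,k)\cup\mathcal N(I,k+1),\label{eq:a}\\
\dist\big(u(t+\delta),\mathcal D(I,k)\big)&\le\tfrac14De^{-k}&&\text{for all }u\in\mathcal N(I,4k).\label{eq:b}
\end{align}
Abbreviate $\Psi=\Psi(\delta,k)$. On $\mathcal H_I$, condition \eqref{eq:a} involves at most $4e^{16c_2\Psi}$ pairs. By Lemma \ref{lem:two} and \eqref{eq:Psi}, it fails with conditional probability at most $16e^{-\Psi}$. By Lemma \ref{lem:list}, the corresponding bound for \eqref{eq:b} is $\exp(64c_2\Psi-ck^2/\delta)$. This is at most $e^{-\Psi}$ for small $\delta_0$, because $\sigma(\lambda)\to0$.

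Choose $\delta_0$ so small that also
\[
17\sum_{\delta\le\delta_0\text{ dyadic}}\frac T\delta\sum_{k\ge1}e^{-k/\sqrt\delta}\le\eta .
\]
Then, with probability at least $1-\eta$, conditions \eqref{eq:a} and \eqref{eq:b} hold for all $k$ and all $I$ for which $\mathcal H_I$ occurs. We work on this event.

\medskip\noindent\textbf{Step 2.} We show that if $\mathcal H_I$ occurs and $u,u'$ are admissible for $I$, then $w=u-u'$ satisfies, for every real $\ell\ge1$,
\begin{equation}\label{eq:step}
|w(t)|\le De^{-\ell}\quad\Longrightarrow\quad\sup_I|w|\le D\exp\big(-\ell+c_4\ell\sigma(\ell/\delta)\big).
\end{equation}
Let $k=\lfloor\ell\rfloor$, and let $\pi_lu\in\mathcal N(I,l)$ approximate $u$ at time $t$. As $\mathcal U$ is finite, $\pi_lu=u$ on $I$ for large $l$. Join $u$ to $u'$ by the chain
\[
u,\ \dots,\ \pi_{k+1}u,\ \pi_ku,\ \pi_ku',\ \pi_{k+1}u',\ \dots,\ u' .
\]
Each level $l\ge k$ contributes at most three links, of length at most $3De^{-l}$ at time $t$. The expression $w(t+r)-e^{-rA}w(t)$ is additive along the chain. Hence \eqref{eq:a} gives
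\[
\sup_I|w|\le|w(t)|+9D\sum_{l\ge k}e^{-l}g_le^{g_l}.
\]
We have $g_l\le(l/k)^{3/2}g_k$, and $g_l\le l/4$ if $\delta_0$ is small. Splitting the sum at $l=2k$ therefore bounds it by $ce^{-k}g_ke^{3g_k}$. Thus
\[
\sup_I|w|\le De^{-\ell}\big(1+cg_ke^{3g_k}\big)\le De^{-\ell+(c+3)g_k}.
\]
Since $\ell\sigma(\ell/\delta)$ increases with $\ell$, this proves \eqref{eq:step}. The constant $c_4$ does not depend on $\delta_0$, so we may also require $c_4\epsilon(1/\delta_0)\le1/4$.

\medskip\noindent\textbf{Step 3.} We show that $\mathcal H_I$ occurs for every $I$, by induction from short intervals to long ones. For very short intervals it follows from \eqref{eq:Psi}, because $\mathcal U$ is finite.

Let $I'$ have length $2\delta\le\delta_0$, and suppose that some solution is admissible for it. Let $I=[t,t+\delta]$ end where $I'$ begins. Every $u$ admissible for $I'$ is admissible for $I$. By the induction hypothesis and \eqref{eq:step},
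\[
|u(t+\delta)-(\pi_{4k}u)(t+\delta)|\le De^{-3k}\le\tfrac14De^{-k}.
\]
By \eqref{eq:b}, $u(t+\delta)$ lies within $\frac12De^{-k}$ of $\mathcal D(I,k)$. Picking one admissible solution in each occupied ball gives
\[
\#\mathcal N(I',k)\le e^{c_1\Psi(\delta,k)}\le e^{c_2\Psi(2\delta,k)} .
\]
This is $\mathcal H_{I'}$.

\medskip\noindent\textbf{Step 4.} Let $u,u'\in\mathcal U$ start no later than $r$, and put $w=u-u'$. Partition $(r,T]$ into the maximal dyadic intervals $[t,t+\delta]$ with $\delta\le\delta_0$ and $t-\delta\ge r$. Their lengths are nondecreasing. Each length below $\delta_0$ occurs at most twice, and $\delta_0$ occurs at most $T/\delta_0$ times.

Given $\theta\in(0,1)$, choose $\ell_*\ge1$ such that $c_4(2+T/\delta_0)\epsilon(\ell_*)\le1-\theta$. Suppose that $|w(r)|<De^{-\ell_0}$ with $\ell_0\ge\ell_*/\theta$. By continuity, this bound persists up to the beginning of some interval of the partition. Let $d_0,d_1,\dots$ be the lengths from there on, and set
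\[
\ell_{i+1}:=\ell_i\big(1-c_4\sigma(\ell_i/d_i)\big).
\]
Apart from at most $T/\delta_0$ terms, the numbers $\ell_i/d_i$ form two sequences, each decreasing by a factor of at least two at every step. Induction gives $\ell_i\ge\theta\ell_0\ge\ell_*$ for all $i$. With $a_\theta:=e^{-\ell_*/\theta}$, we conclude from \eqref{eq:step} that
\begin{equation}\label{eq:hold}
|w(r)|<a_\theta D\quad\Longrightarrow\quad|w(t)|\le D^{1-\theta}|w(r)|^\theta\quad\text{for }t\ge r,
\end{equation}
as long as neither solution has left the closed ball of radius $D$.

Now take $R$ so large that $\sup_{[0,T]}|u^{0,0}|\le R$ with probability at least $1-\eta$, and let $u^{0,0}\in\mathcal U\subset\mathcal U_{R,T}$. Since $a_{1/2}$ is independent of $D$, we can choose $D$ with
\[
2R<a_{1/2}D,\qquad R+\sqrt{2RD}<D .
\]
Apply \eqref{eq:hold} with $\theta=1/2$ to $u^{s,v}$ and $u^{0,0}$, at $r=s$. It shows that no member of $\mathcal U$ reaches the boundary of the ball. Hence, with probability at least $1-2\eta$, \eqref{eq:equi} holds on $\mathcal U$ with $K=2D^{1-\theta}a_\theta^{-\theta}$.

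This constant is independent of $\mathcal U$. Exhausting $\mathcal U_{R,T}$ by finite families, and then letting $\eta\to0$ and $R\to\infty$, verifies the hypothesis of Lemma \ref{lem:ext} for every $\theta<1$.

The covering bounds of Step 3 are also independent of $\mathcal U$. The same exhaustion shows that, for dyadic $s'<t'$, the images of balls under $\varphi_{s',t'}$ are totally bounded. For arbitrary $s<t$, write $\varphi_{s,t}=\varphi_{t',t}\circ\varphi_{s',t'}\circ\varphi_{s,s'}$ with dyadic $s'<t'$ in $(s,t)$. This completes the proof of Theorem \ref{thm:flow}. \qed

\subsection{Proof of Theorem \ref{thm:no}}\label{ss:no}
The coordinate along $e_2$ will serve as a clock. The high modes will store a sequence of signs, which the coefficient $g$ reads as time passes.

\medskip\noindent\textbf{Step 1.} We define the initial values. For $n\ge2$, let $B_n:=n^22^n$ and $I_n:=[2^{-n},2^{1-n}]$. The set
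\[
\Big\{4^{-n^2}\sum_{2^n\le k<2^{n+1}}a_ke_k:\ a_k\in\{1,\dots,2^{n^2}\}\Big\}
\]
has $2^{B_n}$ elements. Label them as $z_n(w_n)$ with $w_n\in\{-1,1\}^{B_n}$. We also allow the zero word, with $z_n(0):=0$. The eigenvalues involved are at most $cn^22^n$. Hence there is $c_5\ge1$ such that
\begin{equation}\label{eq:sep}
\big|e^{-tA}\big(z_n(w_n)-z_n(w_n')\big)\big|\ge r_n:=e^{-c_5n^2}\qquad\text{for }t\in I_n,\ w_n\ne w_n' .
\end{equation}
For a sequence $w=(w_n)_{n\ge2}$ with finitely many nonzero words, put
\[
z^w(t):=e^{-tA}\Big(e_2+\sum_nz_n(w_n)\Big).
\]
Let $\mathcal K$ consist of all points $x_0e_1+z^w(0)$ with $x_0\in\mathbb Q\cap[0,1]$. Since $|A^mz_n|\le(cn^22^n)^m2^{n/2-n^2}$, this countable set is bounded in every $D(A^m)$.

\medskip\noindent\textbf{Step 2.} We define $g$. Divide $I_n$ into $B_n$ equal intervals, and let $\chi_{n,i}$ be the symmetric tent function of height one on the $i$th. Put $\chi^w:=\sum_{n,i}w_{n,i}\chi_{n,i}$ and $\Lambda:=12c_5$. For $x\in\mathbb R$ define
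\[
g\big(xe_1+z^w(t)\big):=\begin{cases}\Lambda\min\{x^+,r_n\}\chi^w(t),&t\in I_n,\ n\ge2,\\0,&t=0\text{ or }t\ge1/2.\end{cases}
\]
The right side is bounded and Lipschitz in $x$. It is Lipschitz in $t$, uniformly in $x$ and $w$, because $r_n2^nB_n$ is bounded. By \eqref{eq:sep}, replacing $w$ by $w'$ changes it by at most $2\Lambda|z^w(t)-z^{w'}(t)|$.

For $t,t'\le1$, the coordinate along $e_2$ and the bound in $D(A)$ give
\[
|t-t'|\le c|z^w(t)-z^{w'}(t')|,\qquad|z^{w'}(t)-z^{w'}(t')|\le c|t-t'| .
\]
Points with $t\le1/2$ and $t'\ge1$ are a fixed distance apart. Thus $g$ is well defined and Lipschitz on its domain. McShane's theorem and a truncation extend it to a bounded Lipschitz function on $E$.

The solution from $x_0e_1+z^w(0)$ has the form $x(t)e_1+z^w(t)$. Define
\[
X(t):=x_0\exp\Big(\Lambda\int_0^t\chi^w\dd\beta-\int_0^t\big(\lambda_1+\tfrac12\Lambda^2(\chi^w)^2\big)\dd r\Big).
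\]
By local uniqueness, $x=X$ on the event that $X\le r_n$ on $I_n$ for every $n$ with $w_n\ne0$. As $\mathcal K$ is countable, this holds simultaneously for all its points outside one null set.

\medskip\noindent\textbf{Step 3.} We choose the signs. The variables $\gamma_{n,i}:=\int\chi_{n,i}\dd\beta$ are independent centred Gaussians with variance $2^{-n}/(3B_n)$. So $\sum_i|\gamma_{n,i}|$ has mean $n\sqrt{2/(3\pi)}$ and variance at most $2^{-n}$. By the Borel--Cantelli lemma, almost surely there is $n_0$ such that
\[
\sum_i|\gamma_{n,i}|\ge\frac n3,\qquad\max_i\sup_r\Big|\int_0^r\chi_{n,i}\dd\beta\Big|\le1\qquad\text{for all }n\ge n_0 .
\]
Fix such a sample and any $t>0$. Enlarge $n_0$ so that $t_*:=2^{1-n_0}\le t$. For $M>n_0$, take $w_{n,i}=\operatorname{sign}\gamma_{n,i}$ if $n_0\le n\le M$, and $w_n=0$ otherwise. For $x_0>0$, $n_0\le n\le M$ and $r\in I_n$,
\[
\log\frac{X(t_*)}{X(r)}\ge\Lambda\Big(\sum_{l=n_0}^{n-1}\frac l3-2\Big)-c\ge c_5n^2-\log K,
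\]
where $K$ depends on $n_0$ but not on $M$.

Choose a rational $x_0>0$ for which $X(t_*)\in[1/(2K),1/K]$. Then $X\le r_n$ on all the required intervals. Moreover, $x_0\le e^{\lambda_1}r_M$, which tends to zero as $M\to\infty$. Thus, for large $M$, both $x_0e_1+z^w(0)$ and $z^w(0)$ belong to $\mathcal K$, and $x=X$. These initial values are at distance $x_0$, while the solutions at time $t$ are at distance at least $e^{-\lambda_1t}/(2K)$. This rules out uniform continuity on $\mathcal K$. Since $\mathcal K$ is relatively compact, there is no continuous flow. \qed

\subsection{A pathwise stability estimate for the full discretization}\label{ss:stab}
Assume $\tau\le h^2$, and fix $R\ge1$. In this subsection we replace $y^3$ in \eqref{eq:Y} by the increasing Lipschitz function $y\min\{y^2,R^2\}$. A \emph{trajectory} is a solution of this truncated scheme, started at a deterministic index from a deterministic element of $X_h$. It is \emph{alive at $j$} if it has started by then and its maximum norm has been at most $R$ up to and including $j$. Both schemes are uniquely solvable by monotonicity. They therefore agree as long as either solution stays bounded by $R$.

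\begin{proposition}\label{prop:stab}
There is a constant $K_0$ with the following property. For all $R,T,\eta$ there is $\delta_0>0$, independent of $h$ and $\tau$, such that every finite family of trajectories satisfies, with probability at least $1-\eta$,
\[
\norm{Y_j-Y_j'}_\infty\le K_0\norm{Y_i-Y_i'}_\infty .
\]
This holds simultaneously for all $i<j\le J$ with $t_j-t_i\le\delta_0$, and all members $Y,Y'$ that have started by $i$ and are alive at $j-1$.
\end{proposition}

\begin{proof}
A \emph{block} is an index interval $I=[i,i')\subset[0,J)$ whose number of steps $i'-i$ is a power of two dividing $i$. Its length is $\delta=(i'-i)\tau$. We put $\rho:=\sqrt\delta+h$ and $S(I):=S^{i'-i}$, and consider only $\delta\le\delta_0$. For an operator $B$ with kernel $B(x,z)$, define
\[
\norm B_\delta:=\sup_x\int|B(x,z)|e^{\kappa|x-z|/\rho}\dd z .
\]
This norm is submultiplicative, decreases with $\delta$, and dominates the operator norm on $L^\infty$. By Lemma \ref{lem:kernel}, $\norm{S^j}_\delta\le c_6$ for $j\tau\le\delta$. We take $K_0:=2c_6$.

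For $\ell^2$-valued fields $a_j(x)=(a_{j,n}(x))_n$, let $Z_j[a]$ be multiplication by $\sum_na_{j,n}(\beta_n(t_{j+1})-\beta_n(t_j))$. For any index interval $I=[i,i')$, define
\[
M_1(I)[a]:=\sum_{j\in I}S^{i'-j}Z_j[a]S^{j-i},\qquad M_2(I)[a,a']:=\sum_{j\in I}S^{i'-j}Z_j[a]\,M_1([i,j))[a'] .
\]
To a pair of trajectories we associate $a_j=\mathsf a(Y_j,Y_j')$, where
\[
\mathsf a_n(y,y')(x):=\sqrt{\mu_n}\int_0^1\partial_yf_n\big(x,ry(x)+(1-r)y'(x)\big)\dd r .
\]
By \eqref{eq:f} and \eqref{eq:holder}, $\mathsf a$ is bounded in $\ell^2$ and is pointwise $\alpha$-H\"older in $(y,y')$. For this coefficient we abbreviate $M_1(I)[a]$ and $M_2(I)[a,a]$ to $M_1(I)$ and $M_2(I)$. The difference $w_j=Y_j-Y_j'$ satisfies
\[
w_{j+1}=\Phi_jw_j,\qquad\Phi_j:=(\Id+\tau SV_j)^{-1}\big((1+\tau)S+SZ_j[a]P_h\big),
\]
where $V_j$ is multiplication by a function with values in $[0,3R^2]$. Let $\Phi(I)$ be the ordered product of the $\Phi_j$ over $I$.

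A trajectory is \emph{admissible} for a block $I=[i,i')$ if it is alive at $i$ and, unless $I$ is a single step, has started by $i-(i'-i)$. It is then admissible for each subblock at whose beginning it is alive. Our main task is to prove that
\begin{equation}\label{eq:star}
\norm{M_1(I)}_\delta\le\delta^{2/5},\qquad\norm{M_2(I)}_\delta\le\delta^{4/5}
\end{equation}
for all blocks $I$, and all pairs that are admissible for $I$ and alive at $i'-1$. There are five steps.

\medskip\noindent\textbf{Step 1.} We show that if \eqref{eq:star} holds for a pair on $I$ and on all its subblocks, then
\begin{equation}\label{eq:near}
\norm{\Phi(I)-S(I)}_\delta\le3\delta^{2/5}.
\end{equation}
Put $\mathcal R:=\Phi-S-M_1-M_2$. We prove $\norm{\mathcal R(I)}_\delta\le\delta^{4/5}$ by induction on the length. For one step, a Neumann series gives $\norm{\mathcal R}_\tau\le cR^2\tau$. If $I$ has left and right halves $I_-$ and $I_+$, direct multiplication gives
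\begin{gather*}
\mathcal R(I)=S(I_+)\mathcal R(I_-)+\mathcal R(I_+)S(I_-)+\mathcal Q(I),\\
\mathcal Q(I):=(\Phi-S)(I_+)\,(\Phi-S)(I_-)-M_1(I_+)M_1(I_-).
\end{gather*}
The induction hypothesis implies $\norm{\mathcal Q(I)}_\delta\le8\delta^{6/5}$, and likewise on subblocks. Expand the recursion completely, combining adjacent powers of $S$ before taking norms. For small $\delta_0$ this gives
\[
\norm{\mathcal R(I)}_\delta\le c\sum_{l\ge0}2^l(2^{-l}\delta)^{6/5}+cR^2\delta\le\delta^{4/5},
\]
and \eqref{eq:near} follows.

Suppose next that an index interval $I$ of length at most $\delta\le\delta_0$ is partitioned into blocks satisfying \eqref{eq:near}. Let their lengths be $d_l$, each occurring at most four times. Expanding the product in the same way yields, for small $\delta_0$,
\begin{equation}\label{eq:prod}
\norm{\Phi(I)}_\delta\le c_6\prod_l\big(1+3c_6d_l^{2/5}\big)\le K_0 .
\end{equation}

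\medskip\noindent\textbf{Step 2.} We bound local covering numbers. Fix a block $I=[i,i')$ and a cube $Q$ of side $\rho$. Put
\[
\psi(x):=e^{\kappa\dist(x,Q)/\rho},\qquad\norm w_Q:=\norm{w/\psi}_\infty .
\]
Then $\norm{Bw}_Q\le\norm B_\delta\norm w_Q$. For $k\ge0$, let $\mathcal P_k$ be a smallest partition of the admissible trajectories into cells whose $\norm\cdot_Q$-diameter at index $i$ is at most $2Re^{-k}$. These partitions are $\mathcal F_{t_i}$-measurable. We claim that if \eqref{eq:star} holds for all blocks ending by $i$, then
\begin{equation}\label{eq:ent}
\#\mathcal P_k\le\exp(c_7k^6)\qquad\text{for all }k\ge0 .
\end{equation}

The case $k=0$ is clear. For $k\ge1$, the diameter bound is automatic outside $Q_k:=\{\psi\le e^k\}$, a set of diameter at most $ck\rho$. Let $m$ be a power of two with $k\le m<2k$.

If $I$ has fewer than $2m$ steps, then $\rho\le3\sqrt k\,h$. So $Q_k$ meets at most $ck^{9/2}$ elements, and rounding their nodal values proves \eqref{eq:ent}.

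Otherwise, divide the second half of the block preceding $I$ into $m$ blocks of length $\delta'=\delta/(2m)$. Put $\rho':=\sqrt{\delta'}+h\ge\rho/\sqrt{2m}$. All trajectories under consideration are admissible for these blocks and alive throughout them.

Suppose that a group of trajectories has $\norm\cdot_Q$-diameter at most $r$ at the beginning of such a block $I'$, where $r\ge2Re^{1-k}$. Let $w$ be the difference, at that index, between a member and one fixed member. By \eqref{eq:near}, their difference at the end of $I'$ is $S(I')w$ up to an error of $\norm\cdot_Q$-norm at most $r/16$, if $\delta_0$ is small. Lemma \ref{lem:kernel} gives, for $|x-x'|\le\rho'$,
\[
|S(I')w(x)|\le cr\psi(x),\qquad|S(I')w(x)-S(I')w(x')|\le cr\psi(x)\big(|x-x'|/\rho'\big)^{1/4}.
\]
Take a net of $Q_k$ whose spacing is a small fixed multiple of $\rho'$. It has at most $ck^{9/2}$ points. Round the values of $S(I')w/(r\psi)$ there to a small fixed accuracy. This divides the group into at most $\exp(ck^{9/2})$ parts, in each of which the functions $S(I')w$ differ by at most $r\psi/8$ on $Q_k$. At the end of $I'$, each part has diameter at most $\max\{r/4,2Re^{-k}\}\le r/e$. Starting with $r=2R$ and repeating this on the last $k$ blocks proves \eqref{eq:ent}.

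\medskip\noindent\textbf{Step 3.} We estimate the iterated sums for given coefficients. Write $\norm f_*:=\int|f|\psi\dd z$. Let $a,a'$ be adapted fields with $|a_j|_{\ell^2},|a_j'|_{\ell^2}\le\psi$. For $\nu=1,2$, $m\ge2$ and $x,x'\in Q$, we claim that, conditionally on $\mathcal F_{t_i}$,
\begin{equation}\label{eq:mom}
\begin{aligned}
\big\lVert\,\norm{M_\nu(I)(x,\cdot)}_*\big\rVert_{L^m(\Omega)}&\le c(m\delta)^{\nu/2},\\
\big\lVert\,\norm{M_\nu(I)(x,\cdot)-M_\nu(I)(x',\cdot)}_*\big\rVert_{L^m(\Omega)}&\le c(m\delta)^{\nu/2}\big(|x-x'|/\rho\big)^{1/4}.
\end{aligned}
\end{equation}
We use the elementary bounds $q_j^\varkappa*q_l^\varkappa\le c_\varkappa q_{j+l}^{\varkappa/2}$ and $\psi(y')\le\psi(y)e^{\kappa|y-y'|/\rho}$. The Burkholder--Davis--Gundy inequality, with constant $c\sqrt m$, and Lemma \ref{lem:kernel} give, for $i\le j\le i'$,
\[
\norm{M_1([i,j))(y,z)}_{L^m(\Omega)}\le c\sqrt{m\delta}\,\psi(y)\,q_{j-i}^{7\kappa}(y-z).
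\]
A second application gives, for $x\in Q$,
\[
\norm{M_2(I)(x,z)}_{L^m(\Omega)}\le cm\delta\max_{j\in I}\int q_{i'-j}^{16\kappa}(x-y)\psi(y)^2q_{j-i}^{7\kappa}(y-z)\dd y\le cm\delta\,q_{i'-i}^{3\kappa}(x-z).
\]
Integration against $\psi(z)$ and Minkowski's inequality prove the first line of \eqref{eq:mom}. For the second, use the H\"older estimate of Lemma \ref{lem:kernel} on the leftmost kernel, together with $\tau\sum_{j\in I}\rho_{i'-j}^{-1/2}\le c\delta\rho^{-1/2}$.

\medskip\noindent\textbf{Step 4.} We select an event of large probability. For a cell $C\in\mathcal P_k$ and $j\in I$, let $Y_j^C$ be the value of the first member of $C$ that is alive at $j$. If there is none, put $Y_j^C=0$. This defines an adapted process.

A \emph{label of level $k$} is a triple $(C,C',x)$, where $C,C'\in\mathcal P_k$ and $x$ belongs to a fixed $\rho e^{-k}$-net of $Q$ with at most $ce^{3k}$ points. Its coefficient is $\mathsf a(Y_j^C,Y_j^{C'})$.

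Consider two labels of levels $k$ and $k+1$, with coefficients $a,a'$ and points $x,x'$ satisfying $|x-x'|\le2\rho e^{-k}$. Put $b_j:=a_j'-a_j$ if
\begin{equation}\label{eq:trunc}
|a_j'-a_j|_{\ell^2}\le c_8R^\alpha e^{-\alpha k}\psi\quad\text{everywhere},
\end{equation}
and $b_j:=0$ otherwise. The constant $c_8$ is specified in Step 5. The two \emph{increments} between these labels are
\begin{gather*}
M_1[b](x',\cdot)+M_1[a](x',\cdot)-M_1[a](x,\cdot),\\
\big(M_2[b,a']+M_2[a,b]\big)(x',\cdot)+M_2[a,a](x',\cdot)-M_2[a,a](x,\cdot),
\end{gather*}
all taken on $I$. When \eqref{eq:trunc} holds for every $j\in I$, they are the true differences of the kernel rows belonging to the two labels.

Let $\Xi_\nu(I,Q)$ be the largest $\norm\cdot_*$-norm of a row of $M_\nu$ at level zero, plus the sum over $k$ of the largest $\norm\cdot_*$-norm of a $\nu$th increment between levels $k$ and $k+1$. Let $\mathcal H_{I,Q}\in\mathcal F_{t_i}$ be the event \eqref{eq:ent}. On this event there are at most $\exp(c(k+1)^6)$ increments at level $k$. Apply \eqref{eq:mom} with $m=40(k+1)^6$, and bound the $m$th power of the maximum by the sum. We obtain
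\[
\big\lVert\mathbf 1_{\mathcal H_{I,Q}}\Xi_\nu(I,Q)\big\rVert_{L^{40}(\Omega)}\le c_R\,\delta^{\nu/2}\sum_{k\ge0}(k+1)^6e^{-k\min\{\alpha,1/4\}}\le c_R\,\delta^{\nu/2},
\]
where $c_R$ denotes a constant depending also on $R$. By Markov's inequality,
\[
\PP\big(\mathcal H_{I,Q}\cap\{e^{2\kappa}\Xi_\nu(I,Q)>\delta^{2\nu/5}\}\big)\le c_R\,\delta^4 .
\]
For each length $\delta$, cover $\mathcal O$ by at most $c\delta^{-3/2}$ cubes. There are at most $T/\delta$ blocks of that length. The total probability of these exceptional events is therefore at most $c_RT\delta_0^{3/2}\le\eta$, for small $\delta_0$. We work outside their union.

\medskip\noindent\textbf{Step 5.} We prove \eqref{eq:star} by induction on the right endpoint $i'$. Assume that it holds for all blocks ending before $i'$, and let $I=[i,i')$. By Step 2, $\mathcal H_{I,Q}$ occurs for every $Q$.

For $j\in I$, the interval $[i,j)$ is a union of subblocks of distinct lengths, all ending before $i'$. If two admissible trajectories lie in one cell of $\mathcal P_k$ and are alive at $j$, then \eqref{eq:prod} bounds their difference at $j$ by $2K_0Re^{-k}\psi$.

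Now let $Y,Y'$ be admissible and alive at $i'-1$, and let $x\in Q$. At each level take the cells containing $Y$ and $Y'$, and a net point nearest to $x$. By the preceding bound and \eqref{eq:holder}, these labels satisfy \eqref{eq:trunc} for all $j\in I$, with $c_8$ depending only on $K_0$, $C_F$ and $\sum_n\mu_n$. The increments therefore telescope. The family is finite and the kernels are continuous, so the limit is the row $M_\nu(I)(x,\cdot)$ of the pair $Y,Y'$. Since $e^{\kappa|x-z|/\rho}\le e^{2\kappa}\psi(z)$,
\[
\norm{M_\nu(I)}_\delta\le e^{2\kappa}\max_Q\Xi_\nu(I,Q)\le\delta^{2\nu/5}.
\]
This proves \eqref{eq:star}.

Finally, let $i,j,Y,Y'$ be as in the proposition. Partition $[i,j)$ into the maximal blocks $[l,l')$ that are single steps or satisfy $l-(l'-l)\ge i$. Both trajectories are admissible for these blocks. Each length occurs at most three times near $i$ and once near $j$. Estimate \eqref{eq:prod} completes the proof.
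\end{proof}

\subsection{Proof of Theorem \ref{thm:AC}}\label{ss:AC}
\noindent\textbf{Step 1.} We transfer Proposition \ref{prop:stab} to the exact equation. Take $T\in\mathbb N$ and finitely many solutions with dyadic starting times and initial values in $\mathsf E_0$. Let $h\to0$ with dyadic $\tau\le h^2$. By \eqref{eq:fixed}, along a subsequence their approximations converge almost surely in the maximum norm. The events of Proposition \ref{prop:stab} occur infinitely often with probability at least $1-\eta$. Thus, with that probability,
\begin{equation}\label{eq:exact}
\norm{y(t)-y'(t)}_\infty\le K_0\norm{y(r)-y'(r)}_\infty,\qquad r\le t\le\min\{r+\delta_0,T\},
\end{equation}
for all pairs that have started by $r$ and have maximum norm below $R$ up to $t$. Here we first take dyadic $r,t$ and then use continuity. By exhaustion, the statement extends to the whole countable family.

\medskip\noindent\textbf{Step 2.} We remove the condition on the norms. Take $R_0$ so large that $\sup_{[0,T]}\norm{y^{0,0}}_\infty\le R_0$ with probability at least $1-\eta$. Use \eqref{eq:exact} with $R_1:=(2K_0+2)R_0$, and call the resulting time scale $\delta_1$. Comparing with $y^{0,0}$, we see that with probability at least $1-2\eta$, every member of $\mathcal U_{R_0,T}$ stays below $R_1$ for a time $\delta_1$ after its start.

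Let $s_1$ be a multiple of $\delta_1$, and consider finitely many members started in $(s_1-\delta_1,s_1]$. Start two further solutions at $s_1$ from the pointwise maximum and minimum of their values, truncated at $\pm R_1$. On the event just described, these two solutions enclose the others, by the comparison principle. They satisfy \eqref{eq:moment} with a bound independent of the finite collection.

There are finitely many $s_1\le T$. Hence there is $R_2$ such that, with probability at least $1-3\eta$, all members of $\mathcal U_{R_0,T}$ stay below $R_2$ up to time $T$. Apply \eqref{eq:exact} with $R_2$, and iterate it in time. This gives \eqref{eq:equi} with $\theta=1$, with probability at least $1-4\eta$. Letting $\eta\to0$ and $R_0\to\infty$, we obtain the locally Lipschitz flow from Lemma \ref{lem:ext}.

\medskip\noindent\textbf{Step 3.} We prove \eqref{eq:conv}. Fix $\varepsilon\in(0,1/2)$ and $\eta>0$. Choose $R$ and $K$ so that, with probability at least $1-\eta$, the maps $\varphi_{0,t}$, $t\le T$, are bounded by $R-1$ and $K$-Lipschitz on the unit neighbourhood of $\mathcal K$.

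Iterate Proposition \ref{prop:stab}, and use the $L^\infty$-stability of $P_h$ from Lemma \ref{lem:kernel}. After enlarging $K\ge1$, for small $h$ every finite family of truncated trajectories started at index $0$ satisfies
\[
\norm{Y_j^v-Y_j^{v'}}_\infty\le K\norm{v-v'}_\infty
\]
with probability at least $1-\eta$, provided that both are alive at $j-1$. For $j=0$ this bound holds unconditionally.

Choose a finite $\varepsilon/K$-net $V_0\subset C_c^\infty(\mathcal O)$ of $\mathcal K$, contained in its unit neighbourhood. By \eqref{eq:fixed}, for small $h$ the errors for all $v_0\in V_0$ are at most $\varepsilon$, with probability at least $1-\eta$. These approximations are then bounded by $R-1+\varepsilon$, so they also solve the truncated scheme.

Let $V\subset\mathcal K$ be finite, and use the family with initial values $V\cup V_0$. If $v\in V$ and $v_0$ is a nearest net point, induction on $j$ shows that the truncated trajectory from $v$ stays within $\varepsilon$ of $Y^{v_0}_j$ and remains alive. It is therefore the solution of \eqref{eq:Y}. The triangle inequality gives
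\[
\PP\Big(\max_{v\in V}\max_{0\le j\le J}\norm{Y_j^v-\varphi_{0,t_j}(v)}_\infty>3\varepsilon\Big)\le3\eta
\]
for all $h$ below a threshold independent of $V$. Let $V$ increase to a dense subset of $\mathcal K$. Since both maps are continuous in $v$, this proves \eqref{eq:conv}. \qed

\section{Conclusions}\label{sec:concl}
Whether Lipschitz coefficients suffice for a stochastic flow depends on the growth of the eigenvalues. On the logarithmic scale, the threshold is $\lambda_k\asymp k\log^2k$. In three dimensions, pointwise noise with a H\"older continuous derivative gives a flow for the Allen--Cahn equation, and the finite element Euler scheme converges to it uniformly on compact sets of initial values.

We have not proved a rate in \eqref{eq:conv}, nor determined the threshold beyond the logarithmic scale. Also, the coefficient in Theorem \ref{thm:no} is nonlocal. Whether \eqref{eq:holder} can be omitted for pointwise coefficients in three dimensions remains open.

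\begin{thebibliography}{99}\small
\bibitem{Arnold} L. Arnold, \emph{Random Dynamical Systems}, Springer, 1998.
\bibitem{AS} L. Arnold and M. Scheutzow, Perfect cocycles through stochastic differential equations, \emph{Probab. Theory Related Fields} 101 (1995).
\bibitem{BCL} G. Bai, J. Cui and B. Li, Maximal $L^p$-$L^q$ regularity of finite element methods for stochastic parabolic equations in polygonal domains, arXiv:2610.25275.
\bibitem{Davie} A. M. Davie, Differential equations driven by rough paths: an approach via discrete approximation, \emph{Appl. Math. Res. Express} (2008).
\bibitem{Davies} E. B. Davies, \emph{Heat Kernels and Spectral Theory}, Cambridge University Press, 1989.
\bibitem{Dudley} R. M. Dudley, The sizes of compact subsets of Hilbert space and continuity of Gaussian processes, \emph{J. Funct. Anal.} 1 (1967).
\bibitem{EM} N. Elia and S. K. Mitter, Stabilization of linear systems with limited information, \emph{IEEE Trans. Automat. Control} 46 (2001).
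\bibitem{EN} F. Evangelopoulos-Ntemiris, Fully discrete stochastic maximal regularity and $H^\infty$-calculus for second-order elliptic operators, arXiv:2609.07436.
\bibitem{Flandoli} F. Flandoli, \emph{Regularity Theory and Stochastic Flows for Parabolic SPDEs}, Gordon and Breach, 1995.
\bibitem{FP} C. Foias and G. Prodi, Sur le comportement global des solutions non-stationnaires des \'equations de Navier--Stokes en dimension 2, \emph{Rend. Sem. Mat. Univ. Padova} 39 (1967).
\bibitem{GH} A. Gerasimovi\v cs and M. Hairer, H\"ormander's theorem for semilinear SPDEs, \emph{Electron. J. Probab.} 24 (2019).
\bibitem{GT} M. Gubinelli and S. Tindel, Rough evolution equations, \emph{Ann. Probab.} 38 (2010).
\bibitem{HP} M. Hairer and \'E. Pardoux, A Wong--Zakai theorem for stochastic PDEs, \emph{J. Math. Soc. Japan} 67 (2015).
\bibitem{HN} R. Hesse and A. Neam\c tu, Global solutions for semilinear rough partial differential equations, \emph{Stoch. Dyn.} 22 (2022).
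\bibitem{Kunita} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations}, Cambridge University Press, 1990.
\bibitem{KvN} M. Kunze and J. van Neerven, Continuous dependence on the coefficients and global existence for stochastic reaction diffusion equations, \emph{J. Differential Equations} 253 (2012).
\bibitem{Lady} O. Ladyzhenskaya, \emph{Attractors for Semigroups and Evolution Equations}, Cambridge University Press, 1991.
\bibitem{LZ} B. Li and Q. Zhou, Pathwise uniform convergence of a full discretization for a three-dimensional stochastic Allen--Cahn equation with multiplicative noise, arXiv:2405.03016.
\bibitem{LQ} Z. Liu and Z. Qiao, Strong approximation of monotone stochastic partial differential equations driven by multiplicative noise, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 9 (2021).
\bibitem{MP} A. K. Majee and A. Prohl, Optimal strong rates of convergence for a space-time discretization of the stochastic Allen--Cahn equation with multiplicative noise, \emph{Comput. Methods Appl. Math.} 18 (2018).
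\bibitem{Mohammed} S.-E. A. Mohammed, Nonlinear flows of stochastic linear delay equations, \emph{Stochastics} 17 (1986).
\bibitem{MZZ} S.-E. A. Mohammed, T. Zhang and H. Zhao, The stable manifold theorem for semilinear stochastic evolution equations and stochastic partial differential equations, \emph{Mem. Amer. Math. Soc.} 196 (2008).
\bibitem{vNV} J. van Neerven and M. Veraar, Maximal inequalities for stochastic convolutions and pathwise uniform convergence of time discretisation schemes, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 10 (2022).
\bibitem{Skorohod} A. V. Skorohod, \emph{Random Linear Operators}, Reidel, 1984.
\bibitem{Wang} B. Wang, Weak pullback attractors for mean random dynamical systems in Bochner spaces, \emph{J. Dynam. Differential Equations} 31 (2019).
\end{thebibliography}
\end{document}
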